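\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,natbib}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{X}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title{Higher-order accuracy of the high-dimensional bootstrap\\ under arbitrary covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Edgeworth expansions of every order for sums of $n$ independent vectors in dimension $p \gg n$, uniformly over rectangles and unions of polyhedra. The covariance matrix may be arbitrary, and in particular singular. Up to powers of $\log(np)$ and of the number of bootstrap replicates, we deduce the following rates. Two-sided simultaneous intervals from the empirical or the wild bootstrap have coverage error $n^{-1}$, where previous bounds for general covariance stop at $n^{-1/2}$. For the de-sparsified Lasso with an independent pilot estimate and sparsity $s_0$, the coverage error is $s_0^2/n$. The double wild bootstrap attains $n^{-1}$ for one-sided tests. Finally, a new reweighted wild bootstrap attains any prescribed power of $n^{-1}$, also for discrete data.
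\end{abstract}

\section{Introduction}

Simultaneous confidence intervals and multiple tests in high-dimensional models are commonly calibrated by bootstrapping a maximum. \citet{dbz} developed this approach for linear models with non-Gaussian and heteroscedastic errors. They motivated several of their choices by the higher-order accuracy which the bootstrap enjoys in low dimensions \citep{hall92,mammen}. Their theorems, however, concern consistency only.

Whether higher-order accuracy persists in such problems has remained open. The covariance matrix of $p$ regression scores has rank at most $n$, while existing high-dimensional Edgeworth expansions need eigenvalues bounded away from zero. The same obstacle arises for confidence bands, for all pairwise comparisons, and for strongly correlated test statistics, which is where the bootstrap gains most over a Bonferroni correction.

We consider
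\[
S = n^{-1/2}\sum_{i=1}^n \xi_i,\qquad \Sigma = \mathrm{Cov}(S),
\]
with independent centered $\xi_i\in\R^p$. For every $k$, we expand the law of $S$ with an error of order $n^{-(k+1)/2}$, up to logarithmic factors, without restricting $\Sigma$. We then derive higher-order accuracy for several bootstrap methods.

\subsection{Related work and our contribution}

The theory of \citet{dbz} and \citet{zc} builds on \citet{cck13}. For general covariance, the approximation error was improved by \citet{dz}, and then, up to logarithms, to $n^{-1/4}$ by \citet{cckk22} and to $n^{-1/3}$ by \citet{gz}. The rate $n^{-1/2}$ was reached very recently by \citet{lm} and \citet{cckk26}; see also \citet{optimal}. This is the limit of Gaussian approximation for skewed data, and the subject of the present paper is what lies beyond it.

\paragraph{Recent work on expansions.}
\citet{koike} proved a one-term Edgeworth expansion on rectangles and second-order accuracy of a double wild bootstrap, assuming Stein kernels and a non-degenerate $\Sigma$. \citet{sf} treat other order statistics. \citet{selfnorm} gives expansions of any order for self-normalized sums, under spectral bounds on $\Sigma$ and Cram\'er conditions. These works have explicit logarithmic factors, which we do not, and their smoothness conditions are not comparable to ours. To our knowledge, no expansion was available for arbitrary covariance in high dimensions.

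\medskip
Our main tool is a bound on derivatives of all orders of the Gaussian measure of a polyhedron, with no condition on the angles between its facets (Proposition \ref{prop.hermite}). It rests on a relative form of the surface area inequality of \citet{nazarov}. Bounds of all orders for independent coordinates go back to \citet{aht}, and \citet{fklz} used integration over facets for low orders under angle conditions.

Several other ingredients are borrowed. We use the expansion of \citet{bergstrom}. Smoothing by a Gaussian component of the summands appears in \citet{zhilova} and \citet{dz}. Coverage with finitely many replicates was studied in fixed dimension by \citet{hall86} and \citet{lam}, and the double bootstrap is due to \citet{beran}.

\section{Edgeworth expansions for high-dimensional sums}

Let $n\ge3$. Write $\|u\|_\Sigma=(u^T\Sigma u)^{1/2}$, and $\|u\|_0$ for the number of non-zero entries of $u$. Fix an order $k\ge1$ and an exponent $\nu\ge0$. We use two assumptions, in which $K\ge1$ may grow with $n$.
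\begin{description}
\item[(A1)] $(\EE|u^T\xi_i|^q)^{1/q}\le K(q\|u\|_0)^\nu\|u\|_\Sigma$ for all $i$, $q\ge2$ and $u\in\R^p$.
\item[(A2)] The law of each $\xi_i$ is within $n^{-2k-3}$ in total variation of the law of some $\xi_i'=U_i+V_ig_i$. Here $V_i$ is a random matrix, $g_i$ is a standard Gaussian vector independent of $(U_i,V_i)$, and for all $u$,
\[
\EE\|V_i^Tu\|_2^2\ge K^{-2}\Var(u^T\xi_i),\qquad (\EE\|V_i^Tu\|_2^4)^{1/4}\le K(4\|u\|_0)^\nu\|u\|_\Sigma .
\]
\end{description}

\paragraph{Justification of (A1) and (A2).}
Assumption (A1) holds for i.i.d.\ vectors which are sub-Gaussian or sub-exponential in the usual sense, that is, uniformly over standardized linear forms. This allows every covariance matrix. It also holds if the coordinates are uniformly sub-exponential and the eigenvalues of $\Sigma$ are bounded below. For the scores of the de-sparsified Lasso it is automatic, see Section \ref{app.lasso}.

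Assumption (A2) replaces Cram\'er's condition. It does not require a density in $\R^p$, since $V_i$ may have a single column. Consider regression scores $\xi_i=\eps_iz_i$ satisfying (A1), with fixed or random, possibly discrete, $z_i$. Suppose that given $z_i$, the error has bounded variance and a density at least $c$ on some interval of length $2c$. Put $\sigma=c/\sqrt{(4k+8)\log n}$. The law of $\eps_i$ then contains, with weight $c\sigma$, a Gaussian of standard deviation $\sigma$ centered in and truncated to that interval. Removing the truncation gives (A2) with $K^2$ of order $\log^{3/2}n$. The same argument covers linear images of independent variables with such densities.

\medskip
For $L\ge\max\{2,\log(np)\}$, let $\cP(L)$ consist of the disjoint unions of at most $e^L$ polyhedra, each defined by at most $e^L$ strict or weak linear inequalities whose normal vectors $a$ have $\|a\|_0\le L$. This class contains all rectangles and is closed under translations.

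Let $\chi_m(t)$ be the average over $i$ of the $m$th cumulant of $t^T\xi_i$. The Edgeworth polynomials $R_j$ are defined by the formal identity
\[
\exp\Big\{\sum_{j\ge1}z^j\frac{\chi_{j+2}(t)}{(j+2)!}\Big\}=\sum_{j\ge0}z^jR_j(t).
\]
For a set $A$ and a covariance matrix $H$ put
\[
f_H(x)=\PP[x+\cN(0,H)\in A],\qquad Q_j(A)=R_j(\nabla)f_\Sigma(0).
\]
Only derivatives along the range of $\Sigma$ occur. Thus $Q_0=\cN(0,\Sigma)$, and for $j\ge1$, $Q_j$ is a signed measure of total mass zero with a polynomial density with respect to $Q_0$. It depends only on cumulants up to order $j+2$, and $Q_j(-A)=(-1)^jQ_j(A)$.

\begin{theo}\label{th.edge}
Assume (A1) and (A2). There is $C=C(k,\nu)$ such that for all $A\in\cP(L)$,
\[
\Big|\PP[S\in A]-\sum_{j=0}^kn^{-j/2}Q_j(A)\Big|\le\frac{(KL)^C}{n^{(k+1)/2}},\qquad \max_{j\le k}|Q_j(A)|\le(KL)^C .
\]
\end{theo}

A proof is given in Section \ref{app.edge}. The expansion is informative for $p$ as large as $\exp(n^c)$, for some $c>0$.

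\section{Simultaneous inference with the bootstrap}

Assume from now on that all $\Sigma_{jj}>0$. Let $T(x)$ be $\max_j|x_j|$ (two-sided) or $\max_jx_j$ (one-sided). Deterministic weights can be absorbed into the coordinates.

We analyze the bootstrap as it is computed, with $B$ replicates $S_1,\ldots,S_B$ and a level $\alpha\in(0,1)$ for which $\alpha(B+1)$ is an integer. The critical value $\hat c$ is the $\alpha(B+1)$th largest of $T(S_1),\ldots,T(S_B)$. Multipliers $W_{ib}$ are i.i.d., independent of the data and sub-exponential, with mean zero and variance one. The exponent $C$ below depends only on $k$, $\nu$ and the law of the multipliers.

\subsection{The empirical and the multiplier wild bootstrap}

Suppose we observe $\mu+\xi_1,\ldots,\mu+\xi_n$, with sample mean $\hat\mu$. The replicates are
\[
S_b=n^{-1/2}\sum_iW_{ib}(\xi_i-\bar\xi)\quad\mbox{or}\quad S_b=n^{-1/2}\sum_iN_{ib}(\xi_i-\bar\xi),
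\]
where the $N_{ib}$ are the multinomial counts of the empirical bootstrap.

\begin{theo}\label{th.two}
Let the $\xi_i$ be i.i.d., assume (A1) and (A2) with $k=1$, and let $T$ be two-sided. For both bootstrap methods,
\[
\Big|\PP\big[\sqrt n\,|\hat\mu_j-\mu_j|\le\hat c\ \mbox{for all } j\big]-(1-\alpha)\Big|\le\frac{\{KB\log(4np)\}^C}{n}.
\]
\end{theo}

A proof is given in Section \ref{app.two}. The data may be skewed, and the multipliers may be two-valued.

\subsection{The de-sparsified Lasso}

Consider $Y=\bx\beta^0+\eps$ with a fixed design having columns $X_1,\ldots,X_p$, $p\ge2$, and any group $G\subseteq\{1,\ldots,p\}$. Given a pilot $\hat\beta$ and deterministic score vectors $Z_j$, scaled so that $\|Z_j\|_2^2=n$, the de-sparsified estimator \citep{zz} and its replicates are
\[
\hat b_j=\hat\beta_j+\frac{Z_j^T\hat\eps}{Z_j^TX_j},\qquad S_{b,j}=n^{-1/2}\sum_iW_{ib}Z_{j;i}\hat\eps_i,\qquad \hat\eps=Y-\bx\hat\beta\quad(j\in G).
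\]
With two-sided $T$, let $\mathrm{CI}_j$ be the interval $\hat b_j\pm\hat c\sqrt n/(Z_j^TX_j)$. We assume the following.
\begin{description}
\item[(B1)] The entries of $\bx$ and of the $Z_j$ are bounded by $K$. Moreover $Z_j^TX_j\ge n/K$ and $|Z_j^TX_l|\le K\sqrt{n\log p}$ for $j\in G$, $l\ne j$.
\item[(B2)] The errors are independent and centered, with $(\EE|\eps_i|^q)^{1/q}\le Kq$ for $q\ge2$. Each has a density at least $1/K$ on some interval of length $2/K$.
\end{description}
For nodewise Lasso residuals, (B1) follows from the design assumptions of \citet{dbz} by the Karush--Kuhn--Tucker conditions. The errors may be skewed and heteroscedastic.

\begin{theo}\label{th.lasso}
Assume (B1) and (B2), and let $\hat\beta$ be independent of the errors and the multipliers. Then
\[
\Big|\PP[\beta^0_j\in\mathrm{CI}_j\ \mbox{for all } j\in G]-(1-\alpha)\Big|\le\{KB\log(4np)\}^C\Big(\frac1n+\EE\min\{1,\|\hat\beta-\beta^0\|_1^2\}\Big).
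\]
\end{theo}

A proof is given in Section \ref{app.lasso}. One may compute the Lasso on a separate subsample of size $n/\log n$, a vanishing fraction of the data. If $\beta^0$ has $s_0$ non-zero entries and the compatibility condition holds on this subsample \citep[Th.~6.1]{bvdg}, the bound is $s_0^2/n$ up to logarithms. This is the square of the usual remainder $s_0/\sqrt n$, and no beta-min condition is involved.

\subsection{The double wild bootstrap}

We turn to tests of a hypothesis which specifies $\mu$, so that the $\xi_i$ are observed under the null. Inverting such tests gives confidence regions of the same accuracy. The $\xi_i$ need not be identically distributed.

Take multipliers with $\EE W_{ib}^3=1$, as in \citet{mammen}, and independent copies $W'_{ibc}$. Put $W_{i0}=W'_{ib0}=1$ and, for $0\le b,c\le B$,
\[
S_{bc}=n^{-1/2}\sum_iW_{ib}W'_{ibc}\,\xi_i,\qquad r_b=\#\{c\ge1:T(S_{bc})\ge T(S_{b0})\}+\upsilon_b ,
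\]
where the $\upsilon_b$ are independent uniform variables on $[0,1]$ which break ties. Reject if $r_0$ is among the $\alpha(B+1)$ smallest of $r_0,\ldots,r_B$.

\begin{theo}\label{th.double}
Assume (A1) and (A2) with $k=1$. For either choice of $T$, the rejection probability differs from $\alpha$ by at most $\{KB\log(4np)\}^C/n$.
\end{theo}

A proof is given in Section \ref{app.tests}.

\subsection{A wild bootstrap of arbitrary order}

Flipping signs gives exact tests for symmetric data \citep{abr}. We propose to make the data symmetric up to a high order by random weights, without changing their mean. Given $k$ and $\delta\in(0,1]$, there is a finitely supported variable $\omega^0$ with
\begin{equation}\label{weights}
\EE\omega^0=1,\quad \EE(\omega^0)^2\le1+\delta,\quad|\omega^0|\le C/\delta,\quad\EE(\omega^0)^m=0\ \mbox{ for odd } 3\le m\le k+2 .
\end{equation}
It is constructed in Section \ref{app.tests}. Let $\omega_i=\omega_i^0(1+\delta g_i)$, with independent copies $\omega_i^0$ and independent standard Gaussian $g_i$. With independent Rademacher signs $\zeta_{ib}$, the statistic and its replicates are
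\[
S_0=n^{-1/2}\sum_i\omega_i\xi_i,\qquad S_b=n^{-1/2}\sum_i\zeta_{ib}\,\omega_i\xi_i .
\]

\begin{theo}\label{th.any}
Assume only (A1). For every $k$ and either choice of $T$,
\[
\big|\PP[T(S_0)>\hat c]-\alpha\big|\le\frac{\{KB\log(4np)/\delta\}^C}{n^{(k+1)/2}} .
\]
\end{theo}

A proof is given in Section \ref{app.tests}. There is a single level of resampling, and the data may be lattice-valued. The weights preserve the mean of the statistic under alternatives and inflate its null standard deviations by a factor of at most $1+\delta$. Taking $\delta=1/\log n$ makes this loss vanish at the cost of logarithms in the bound.

\section{Further considerations}

\subsection{The role of the assumptions}

Some smoothness is needed in Theorem \ref{th.edge} already for $p=1$, because of lattice effects. The next example shows that (A1) cannot be weakened to conditions on single coordinates.

Let $\xi_i=(g_i,g_i+I_ig_i')$, with independent standard Gaussian $g_i,g_i'$ and Bernoulli$(1/n)$ variables $I_i$. This is a symmetric Gaussian mixture with uniformly sub-Gaussian coordinates, so $Q_1=0$. For the negative quadrant $A$ and $M=\sum_iI_i$,
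\[
\PP[S\in A]-Q_0(A)=\frac{\arctan\sqrt{1/n}-\EE\arctan\sqrt{M/n}}{2\pi}\sim\frac{1-\EE\sqrt{\mathrm{Poisson}(1)}}{2\pi\sqrt n}.
\]
The constant is positive, so the one-term expansion has an error of exact order $n^{-1/2}$.

\subsection{Conclusions}

Higher-order accuracy of the bootstrap in high dimensions does not require a non-degenerate covariance matrix. Our results have three limitations. The exponents $C$ are not optimized, so the bounds describe rates and not numerical accuracy. The bounds grow with $B$; they cover fixed or polylogarithmic $B$ but not $B=\infty$. Finally, we do not treat coordinatewise studentization by estimated variances, nor a Lasso pilot computed from the same sample.

\appendix
\section{Appendix}

Three propositions on Gaussian integrals over polyhedra lead to a fourth, which bounds the derivatives of $f_H$. Theorem \ref{th.edge} follows from the fourth, and the bootstrap results follow by applying Theorem \ref{th.edge} jointly to a statistic and its replicates. Euclidean norms are written $\|\cdot\|$, and $\Pi_E$ is the orthogonal projection onto $E$.

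\subsection{Gaussian integrals over polyhedra}

Let $F=\{z:a_j^Tz\le c_j,\ j=1,\ldots,N\}$ be a polyhedron in a Euclidean space. We write $\gamma$ and $\varphi$ for the standard Gaussian measure and density on this space and on its subspaces. For a subspace $E$ and $x\in E$, the slice of $F$ at $x$ is $F_x=\{z\in E^\perp:x+z\in F\}$. Put
\[
\|v\|_{[r]}=\max\{\|\Pi_Ev\|:\ E\mbox{ is spanned by at most $r$ of the }a_j\}.
\]
Throughout this subsection, $\lambda\ge\max(2,\log N)$. If $\gamma(F)>0$, the barycenter $\mu_F=\int_Fz\,d\gamma/\gamma(F)$ lies in $F$ and satisfies
\begin{equation}\label{bary}
\|\mu_F\|^2\le2\log(1/\gamma(F)),
\end{equation}
because Jensen's inequality gives $e^{\|\mu_F\|^2}\le\int_Fe^{\mu_F^Tz}d\gamma/\gamma(F)\le e^{\|\mu_F\|^2/2}/\gamma(F)$.

We first show that $F$ can be thin in only a few directions.

\begin{prop}\label{prop.deep}
If $\gamma(F)\ge e^{-\lambda}$, there are a subspace $E$ spanned by at most $\lambda$ of the $a_j$ and a point $y$ with $\|y\|^2\le2\lambda$ such that
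\begin{equation}\label{deep}
c_j-a_j^Ty\ge\tfrac13\|\Pi_{E^\perp}a_j\|\quad\mbox{for all } j.
\end{equation}
\end{prop}

Proof: For $x\in E$ let $\Psi(E,x)=e^{-\|x\|^2/2}\gamma(F_x)\le1$. Start from $E=\{0\}$ and $x=0$, where $\Psi\ge e^{-\lambda}$. Given $(E,x)$, put $y=x+\mu_{F_x}\in F$, and stop if \eqref{deep} holds.

Otherwise take a violating index $j$ and let $u=\Pi_{E^\perp}a_j/\|\Pi_{E^\perp}a_j\|$. Under $\gamma$ conditioned on $F_x$, the variable $u^Tz$ has density $\varphi(t)\gamma(F_{x+tu})/\gamma(F_x)$, where the new slice refers to $E+\R a_j$. This variable is bounded above by a number which exceeds its mean by less than $1/3$. Its density therefore exceeds $3/2$ at some $t$. Replacing $(E,x)$ by $(E+\R a_j,x+tu)$ multiplies $\Psi$ by more than $\frac32\sqrt{2\pi}>e$.

The procedure thus stops within $\lambda$ steps. At that point \eqref{bary} gives $\|y\|^2=\|x\|^2+\|\mu_{F_x}\|^2\le-2\log\Psi\le2\lambda$. \hfill$\Box$

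\medskip
Nazarov's inequality bounds the Gaussian surface area of $F$ by a multiple of $\sqrt{\log(2N)}$. To iterate over faces we need a bound proportional to $\gamma(F)$. This is false for a thin slab, but it holds once the thin directions are discounted.

\begin{prop}\label{prop.surface}
Let $\gamma(F)\ge e^{-\lambda}$, and let the $a_j$ be unit normals of distinct facets, with Gaussian surface measures $w_j$. With $E$ from Proposition \ref{prop.deep} and an absolute constant $C$,
\[
\sum_j\|\Pi_{E^\perp}a_j\|\,w_j\le C\lambda^3\gamma(F).
\]
\end{prop}

Proof: We first show that $F$ can be shrunk slightly without losing too much mass. Put $\kappa=1/(12\lambda)$ and $\theta=\kappa/4$. Let $g,g'$ be independent standard Gaussian vectors, and
\[
F'=\{z:\sqrt{1-\theta^2}\,g'+\theta z\in F\}.
\]
This random polyhedron has the normals $a_j$. Since $\EE\gamma(F')=\gamma(F)$, we have $\gamma(F')\ge e^{-\lambda}/2$ with probability at least $e^{-\lambda}/2$. By Gaussian concentration,
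\[
\PP[\|g'\|_{[\lambda+2]}>4\lambda]\le N^{\lambda+2}e^{-9\lambda^2/2}\le e^{-\lambda}/4 .
\]
Hence, with probability at least $e^{-\lambda}/4$, both $\gamma(F')\ge e^{-\lambda-1}$ and $\|v\|_{[\lambda+2]}\le1/3$ hold, where $v=\kappa g'$.

Fix such a $g'$. Proposition \ref{prop.deep}, applied to $F'$ with $\lambda+1$, gives $E'$ and $y'$. As $\Pi_{E'^\perp}a_j\in E'+\R a_j$, we have $|a_j^T\Pi_{E'^\perp}v|\le\|\Pi_{E'^\perp}a_j\|/3$. So $F'$ contains the point $y'+\Pi_{E'^\perp}v=v+u$, where $u=y'-\Pi_{E'}v$ satisfies $\|u\|^2\le C\lambda$. By convexity, $(g+v)/2\in F'$ whenever $g\in F'+u$. The Cauchy--Schwarz inequality gives
\[
\gamma(F')=\int_{F'+u}e^{u^Tz-\|u\|^2/2}d\gamma\le\gamma(F'+u)^{1/2}e^{\|u\|^2/2},
\]
so $\gamma(F'+u)\ge e^{-C\lambda}$. Averaging over $g'$,
\[
\PP\big[(\sqrt{1-\theta^2}+\theta\kappa/2)g'+\theta g/2\in F\big]\ge e^{-C\lambda}.
\]
The vector on the left is $\cN(0,\sigma^2I)$ with $\sigma^2\ge1-\theta^2+\theta\kappa/2=1+\kappa^2/16$. Thus $\gamma(F/\sigma)\ge e^{-C\lambda}$.

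The set $\{(z,t):z\in tF,\ t>0\}$ is convex, and marginals of log-concave functions are log-concave \citep{prekopa}. So $\ell(t)=\log\gamma(tF)$ is concave, and
\[
\ell'(1)\le\frac{\ell(1)-\ell(1/\sigma)}{1-1/\sigma}\le C\lambda^3 .
\]
The divergence theorem gives $\sum_jc_jw_j=\int_F\mathrm{div}(z\varphi)=\gamma(F)\ell'(1)$ and $\sum_jw_ja_j=-\gamma(F)\mu_F$. By \eqref{deep} and \eqref{bary},
\[
\tfrac13\sum_j\|\Pi_{E^\perp}a_j\|w_j\le\sum_j(c_j-a_j^Ty)w_j=\gamma(F)\{\ell'(1)+\mu_F^Ty\}\le C\lambda^3\gamma(F).\qquad\Box
\]

Define Hermite polynomials by $\exp(tv^Tz-t^2\|v\|^2/2)=\sum_mt^m\He_m(z;v)/m!$. We use the standard facts
\begin{equation}\label{herm1}
\He_m(\cdot\,;v)\varphi=-\partial_v\{\He_{m-1}(\cdot\,;v)\varphi\},\qquad\|\He_m(\cdot\,;v)\|_{L^q(\gamma)}\le C_mq^{m/2}\|v\|^m\quad(q\ge1),
\end{equation}
\begin{equation}\label{herm2}
\He_m(z;v'+v'')=\sum_{l=0}^m\binom ml\He_l(z;v')\He_{m-l}(z;v'')\qquad(v'\perp v'').
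\end{equation}

\begin{prop}\label{prop.hermite}
For each $m\ge0$ there is $C_m$ such that, for every polyhedron $F$ defined by at most $N$ inequalities and every $v$,
\[
\Big|\int_F\He_m(z;v)\,d\gamma\Big|\le C_m\Big\{\lambda^{3m}\gamma(F)\,\|v\|_{[m(\lambda+1)]}^m+N^me^{-\lambda/2}\|v\|^m\Big\}.
\]
\end{prop}

Proof: We use induction on $m$, the case $m=0$ being trivial. If $\gamma(F)<e^{-\lambda}$, apply the Cauchy--Schwarz inequality. Otherwise remove redundant inequalities, normalize the $a_j$, and take $E$ from Proposition \ref{prop.deep}. Put $v'=\Pi_Ev$, $v''=v-v'$ and $\beta=\|v\|_{[m(\lambda+1)]}$. Then $\|v'\|\le\beta$, and
\begin{equation}\label{inherit}
\|\Pi_{E+E_1}v''\|\le\|\Pi_{E+E_1}v\|\le\beta
\end{equation}
whenever $E_1$ is spanned by at most $(m-1)(\lambda+1)+1$ normals. Expand the integrand by \eqref{herm2}.

{\em Terms with $l\ge1$.} Integrate first over the slices $F_x$. Their normals $\Pi_{E^\perp}a_j$ lie in $E+\R a_j$. By \eqref{inherit} and the induction hypothesis, the term is at most a constant times
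\[
\lambda^{3(m-l)}\beta^{m-l}\int_F|\He_l(z;v')|\,d\gamma+N^me^{-\lambda/2}\|v\|^m .
\]
By H\"older's inequality with exponent $\lambda$, the integral is at most $C_l\lambda^{l/2}\beta^l\gamma(F)^{1-1/\lambda}\le eC_l\lambda^{l/2}\beta^l\gamma(F)$. This gives the required bound.

{\em The term $l=0$.} Write the $j$th facet as $c_ja_j+F^j$ with $F^j\subseteq a_j^\perp$, and $v''=\alpha_ja_j+v_j$ with $v_j\perp a_j$. Then $w_j=\varphi(c_j)\gamma(F^j)$, and \eqref{inherit} gives $|\alpha_j|\le\beta\|\Pi_{E^\perp}a_j\|\le\beta$. By \eqref{herm1}, the divergence theorem and \eqref{herm2}, the term equals
\[
-\sum_j\sum_{l=0}^{m-1}\binom{m-1}l\alpha_j^{l+1}\,\He_l(c_j;1)\,\varphi(c_j)\int_{F^j}\He_{m-1-l}(z;v_j)\,d\gamma .
\]
We have $|\He_l(c_j;1)|\varphi(c_j)\le C_me^{-c_j^2/4}$. So the facets with $c_j^2>2\lambda$ contribute at most $C_mNe^{-\lambda/2}\|v\|^m$.

For the other facets, $|\He_l(c_j;1)|\le C_m\lambda^{l/2}$. The normals of $F^j$ lie in the spaces $\R a_j+\R a_i$ and are orthogonal to $a_j$. Hence, by \eqref{inherit}, the induction hypothesis applies to $F^j$ with $\|v_j\|_{[(m-1)(\lambda+1)]}\le\beta$. These facets contribute at most a constant times
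\[
\lambda^{3(m-1)}\beta^m\sum_j\|\Pi_{E^\perp}a_j\|w_j+N^me^{-\lambda/2}\|v\|^m .
\]
Proposition \ref{prop.surface} completes the induction. \hfill$\Box$

\subsection{Proof of Theorem \ref{th.edge}}\label{app.edge}

Let $\cV$ be the range of $\Sigma$. The $\xi_i$ and the columns of $V_i$ lie in $\cV$ almost surely, and by projection we may assume the same for $U_i$. For $v\in\cV$ define
\[
|v|_s=\sup\{u^Tv:\ \|u\|_0\le s,\ \|u\|_\Sigma\le1\}.
\]

\begin{prop}\label{prop.smooth}
Fix $\bar m$, $C_1$ and $C_2$. There is a constant $C$ for which the following holds, with $s=\lceil CL^2\rceil$ and
\[
\rho(v)=C\{KL^3|v|_s+e^{-C_2L}|v|_p\}.
\]
Let $H\succeq e^{-2C_1L}\Sigma$ have range $\cV$ and satisfy
\begin{equation}\label{lower}
u^THu\ge\|u\|_\Sigma^2/(4K^2)\quad\mbox{whenever }\|u\|_0\le s.
\end{equation}
Then, for all $A\in\cP(L)$, $1\le m\le\bar m$ and $x,v_1,\ldots,v_m\in\cV$,
\begin{equation}\label{regular}
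|\partial_{v_1}\cdots\partial_{v_m}f_H(x)|\le\rho(v_1)\cdots\rho(v_m).
\end{equation}
\end{prop}

Proof: Up to a null set, $\{z\in\cV:x+H^{1/2}z\in A\}$ is a disjoint union of at most $e^L$ polyhedra $F$, with normals $H^{1/2}a$, $\|a\|_0\le L$. With $\tilde v=H^{-1/2}v$,
\[
\partial_v^mf_H(x)=\sum_F\int_F\He_m(z;\tilde v)\,d\gamma .
\]
Take $\lambda=C_3L$ and $s\ge\bar m(\lambda+1)L$. Then \eqref{lower} gives $\|\tilde v\|_{[m(\lambda+1)]}\le2K|v|_s$ for each $F$, and also $\|\tilde v\|\le e^{C_1L}|v|_p$. Since $\sum_F\gamma(F)\le1$, Proposition \ref{prop.hermite} yields
\[
|\partial_v^mf_H(x)|\le C_m\big\{(2K\lambda^3|v|_s)^m+e^{(1+m+mC_1-C_3/2)L}|v|_p^m\big\}.
\]
Choose $C_3$ large. Polarization, which costs a factor at most $e^m$, gives \eqref{regular}. \hfill$\Box$

\paragraph{Preliminaries.}
From now on $\Lambda$ denotes any quantity bounded by $(KL)^C$. Put $\bar m=3(k+1)^2+1$, $C_1=k+4$, $\tau=e^{-C_1L}$ and $\Sigma_i=\mathrm{Cov}(\xi_i)$.

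A $1/2$-net on each support shows that $|v|_s\le2\max_u|u^Tv|$, where $u$ ranges over at most $(5p)^s$ vectors with $\|u\|_0\le s$ and $\|u\|_\Sigma\le1$. Assumption (A1) with $q=\max\{\bar m,s\log(5p)\}$ then gives $(\EE|\xi_i|_s^q)^{1/q}\le2eK(qs)^\nu$. The same argument with $s=p$ gives $K$ times a power of $p$. Hence, for $C_2$ large,
\begin{equation}\label{moments}
\EE\rho(\eta)^m\le\Lambda\qquad(m\le\bar m)
\end{equation}
for $\eta=\xi_i$, and likewise for $\eta\sim\cN(0,\Sigma_i)$ and $\eta\sim\cN(0,\Sigma)$.

Call a function {\em regular} if its derivatives obey \eqref{regular}. Say that an operator has {\em size} at most $\epsilon$ if it is a finite sum of operators
\[
f\mapsto\int\partial_{v_1}\cdots\partial_{v_m}f(\cdot+y)\,d\pi(y,v_1,\ldots,v_m),\qquad1\le m\le\bar m,
\]
with signed measures $\pi$ for which the integrals $\int\prod_l\rho(v_l)\,d|\pi|$ add up to at most $\epsilon$. Such an operator maps regular functions to functions bounded by $\epsilon$. These operators commute, and sizes multiply under composition. No order above $\bar m$ will occur.

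Let $\cK_{m,i}$ be the $m$th cumulant of $t^T\xi_i/\sqrt n$, divided by $m!$, with $t$ replaced by $\nabla$. Cumulants are polynomials in moments, so by \eqref{moments} $\cK_{m,i}$ has size at most $\Lambda n^{-m/2}$. Since $f_\Sigma$ is regular, $|Q_j(A)|\le\Lambda$. It therefore suffices to prove the expansion when $n$ exceeds a large fixed power of $KL$.

\paragraph{The Gaussian component.}
Let $|I|\le k+1$. For each $i\notin I$, choose in advance either $H_i=V_iV_i^T$ or $H_i=\Sigma_i$. We claim that
\begin{equation}\label{good}
n^{-1}\sum_{i\notin I}H_i\ \mbox{ satisfies \eqref{lower} with probability at least }1-n^{-2k-3}.
\end{equation}
Fix a support of size at most $s$. Regard the $H_i$ as operators on the vectors with this support, with inner product given by $\Sigma$ and null vectors factored out. By (A1) and (A2), $\EE\|H_i\|^2\le\Lambda$, and the mean of the sum in \eqref{good} has eigenvalues at least $K^{-2}(1-\Lambda/n)\ge3/(4K^2)$. Discard each $H_i$ of norm above $R$. For a suitable $R\le\Lambda$, the eigenvalues of the mean remain at least $1/(2K^2)$.

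Now apply the matrix Chernoff inequality \citep{tropp}. It states that a sum of independent positive semidefinite matrices of dimension at most $s$ and norm at most $R$, whose mean has eigenvalues at least $t$, has an eigenvalue below $t/2$ with probability at most $se^{-t/(8R)}$. Summing over supports, the failure probability is at most $sp^s\exp\{-n/(16K^2R)\}$. This proves \eqref{good}.

Next let $\eta$ be a centered Gaussian vector independent of $S$, with $\Var(a^T\eta)\le\tau_1^2\|a\|_\Sigma^2$ for every normal $a$ used to define $A$. If exactly one of $S$ and $S+\eta$ lies in $A$, then $|a^TS-c|\le|a^T\eta|$ for one of at most $e^{2L}$ hyperplanes $a^Tx=c$ with $\|a\|_\Sigma>0$. Replace the $\xi_i$ by the $\xi_i'$ and condition on the $(U_i,V_i)$. On the event in \eqref{good}, $a^TS$ is Gaussian with standard deviation at least $\|a\|_\Sigma/(2K)$. Therefore
\begin{equation}\label{jitter}
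|\PP[S+\eta\in A]-\PP[S\in A]|\le2Ke^{2L}\tau_1+2n^{-2k-2}.
\end{equation}
Taking $\eta\sim\cN(0,\tau^2\Sigma)$, it remains to expand $\EE\psi(S)$ for $\psi=f_{\tau^2\Sigma}$.

\paragraph{The expansion.}
Let $\cF_if=\EE f(\cdot+\xi_i/\sqrt n)$, define $\cG_i$ in the same way with $\cN(0,\Sigma_i)$, and put $\cD_i=\cF_i-\cG_i$. Since two moments agree, Taylor's formula with integral remainder shows that $\cD_i$ has size at most $\Lambda n^{-3/2}$. A set as a subscript denotes a product. Expand $\prod_i(\cG_i+\cD_i)$ and group the large subsets by their first $k+1$ elements:
\begin{equation}\label{berg}
\prod_i\cF_i=\sum_{|I|\le k}\cD_I\cG_{I^c}+\sum_{|I|=k+1}\cD_I\prod_{i\notin I,\ i<\max I}\cG_i\prod_{i>\max I}\cF_i .
\end{equation}
We apply this identity to $\psi$ and evaluate at $0$.

In a term of the second sum, replace $\xi_i$ by $\xi_i'$ for $i>\max I$ and condition on the $(U_i,V_i)$. Then $\cD_I$ acts on a translate of some $f_H$ with $H\succeq\tau^2\Sigma$. This function is regular on the event in \eqref{good}, and it is always bounded by one. So the term is at most $\Lambda n^{-3(k+1)/2}+2^{k+2}n^{-2k-2}$, and the second sum is at most $\Lambda n^{-(k+1)/2}$.

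For the first sum, give $\cK_{m,i}$ degree $m$ and weight $m-2$. Let $\cT_i$ be the sum of the monomials of weights $1,\ldots,k$ in the formal series $\exp(\sum_{m\ge3}\cK_{m,i})$. It has size at most $\Lambda n^{-3/2}$ and contains all non-constant monomials of degree at most $k+2$. Put
\[
\cE_i=\cF_i-\cG_i(1+\cT_i)=\cD_i-\cG_i\cT_i .
\]
Expand $\cF_i$, and $\cG_i$ in each product, by Taylor's formula up to total degree $k+2$. The polynomial parts cancel by the definition of cumulants. Hence $\cE_i$ has size at most $\Lambda n^{-(k+3)/2}$.

The functions $\cG_{I^c}\psi$ are regular by \eqref{good}. Replacing each $\cD_i$ by $\cG_i\cT_i$ therefore changes the first sum by at most
\[
\Lambda\sum_{j=1}^kn^j\,n^{-(k+3)/2}\,n^{-3(j-1)/2}\le\Lambda n^{-(k+1)/2},
\]
and turns it into $\sum_{|I|\le k}\cT_If_{(1+\tau^2)\Sigma}(0)$.

For $j\le k$, the part of weight $j$ in $\sum_{|I|\le k}\cT_I$ equals that in $\exp(\sum_i\sum_{m\ge3}\cK_{m,i})$, which is $n^{-j/2}R_j(\nabla)$. A remaining monomial with $d$ factors and weight $w>k$ has size at most $\Lambda n^{-w/2-d}$, and there are at most $Cn^d$ of them. Together they contribute at most $\Lambda n^{-(k+1)/2}$. Finally $f_{(1+\tau^2)\Sigma}=\EE f_\Sigma(\cdot+\tau\cN(0,\Sigma))$. By one more derivative and \eqref{moments}, replacing it by $f_\Sigma$ costs at most $\Lambda\tau$. \hfill$\Box$

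\subsection{Proof of Theorem \ref{th.two}}\label{app.two}

Stack the statistic and its replicates into $x=(x_0,\ldots,x_B)$. The event that the statistic exceeds $\hat c$ corresponds to
\[
A=\big\{x:\#\{b\ge1:T(x_b)\ge T(x_0)\}<\alpha(B+1)\big\}.
\]
Partition $A$ by the first signed coordinate attaining $T$ in each block and by the outcomes of the $B$ comparisons. This shows that $A\in\cP(L)$ with $L=(B+1)\log(4np)$. For two-sided $T$ we have $A=-A$. We also use the following fact:
\begin{quote}
$(*)$ A signed measure of total mass $t$, which is invariant under permutations of the blocks and vanishes on the set of ties among the $T(x_b)$, gives $A$ the mass $\alpha t$.
\end{quote}

Let $w_{i0}=1$, and for $b\ge1$ let $w_{ib}=W_{ib}-n^{-1}\sum_lW_{lb}$ or $w_{ib}=N_{ib}-1$. The stacked vector is $n^{-1/2}\sum_iw_i\otimes\xi_i$. Given the weights, its summands are independent and its covariance is $(I+D)\otimes\Sigma$, where $D=n^{-1}\sum_iw_iw_i^T-I$. For both methods, a direct calculation gives
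\begin{equation}\label{D}
|\EE D_{bc}|\le1/n,\qquad\EE D_{bc}^2\le C/n .
\end{equation}
Also $\max_{i,b}|w_{ib}|\le C\log(nB)$, except on an event of probability at most $1/n$.

Fix weights obeying this bound and $\|D\|_F\le1/2$. We have $u^T(w_i\otimes\xi_i)=(\sum_bw_{ib}u_b)^T\xi_i$, and $\sum_bw_{ib}u_b$ has at most $\|u\|_0$ non-zero entries. So (A1) and (A2) hold for the stacked summands with $K$ replaced by $\Lambda$. Since $Q_1(A)=0$ by symmetry, Theorem \ref{th.edge} shows that the conditional probability of $A$ is $f_{H_1}(0)+O(\Lambda/n)$, where $H_t=(I+tD)\otimes\Sigma$.

With $\eta\sim\cN(0,\Sigma)$, the heat equation reads
\[
\partial_tf_{H_t}=\tfrac12\sum_{b,c}D_{bc}\,\EE\,\partial_{e_b\otimes\eta}\partial_{e_c\otimes\eta}f_{H_t}.
\]
Apply it twice, and use Proposition \ref{prop.smooth} with reference covariance $I\otimes\Sigma$, together with \eqref{moments}. By $(*)$, $f_{H_0}(0)=\alpha$. Thus there are deterministic $\ell_{bc}$ with $|\ell_{bc}|\le\Lambda$ and
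\[
\Big|\PP[T(S)>\hat c\mid w]-\alpha-\sum_{b,c}\ell_{bc}D_{bc}\Big|\le\Lambda(n^{-1}+\|D\|_F^2).
\]
This inequality is trivially true when $\|D\|_F>1/2$. On the exceptional event it holds with $\Lambda$ added to the right side. Taking expectations and using \eqref{D} proves the theorem. \hfill$\Box$

\subsection{Proof of Theorem \ref{th.lasso}}\label{app.lasso}

Keep $A$ and $L$ from Section \ref{app.two}, and condition on $h=\hat\beta-\beta^0$. We may assume that $\|h\|_1\le1$ and that $n$ exceeds a large power of $KL$. Let $\mathbf Z$ have columns $Z_j$, $j\in G$, and rows $z_i^T$. Put $\xi_i=\eps_iz_i$. By (B2), the error variances lie between $1/\Lambda$ and $\Lambda$.

We first verify (A1). Let $d=\|u\|_0$ and $d_0=\sqrt{n/\log p}/(2K^2)$. If $d\le d_0$, then (B1) gives $u^T\mathbf Z^T\bx_Gu\ge n\|u\|^2/(2K)$ and $\|\bx_Gu\|\le K\sqrt{nd}\,\|u\|$. Hence
\begin{equation}\label{sparse}
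\|\mathbf Zu\|/\sqrt n\ge\|u\|/(2K^2\sqrt d),
\end{equation}
and so $|z_i^Tu|\le K\sqrt d\,\|u\|\le\Lambda d\|u\|_\Sigma$. If $d>d_0$, then $|z_i^Tu|\le\|\mathbf Zu\|\le\Lambda\sqrt n\|u\|_\Sigma\le\Lambda d\|u\|_\Sigma$. Thus (A1) holds with $\nu=1$ and $K$ replaced by $\Lambda$. Assumption (A2) follows from (B2) as in Section 2.

Put $m_i=(\bx h)_i$ and $\Delta_j=-n^{-1/2}\sum_{l\ne j}Z_j^TX_lh_l$. Both are bounded by $\Lambda\|h\|_1$, and
\[
n^{-1/2}Z_j^TX_j(\hat b_j-\beta_j^0)=S_j+\Delta_j,\qquad\hat\eps_i=\eps_i-m_i .
\]
Non-coverage is therefore the event $n^{-1/2}\sum_i\tilde\xi_i+\tilde\Delta\in A$, where
\[
\tilde\Delta=(\Delta,0,\ldots,0),\qquad\tilde\xi_i=\big(\eps_i,W_{i1}(\eps_i-m_i),\ldots,W_{iB}(\eps_i-m_i)\big)\otimes z_i .
\]
The $\tilde\xi_i$ are independent and centered, with uncorrelated blocks. They satisfy (A1) and (A2) with $\nu=2$ and $K$ replaced by $\Lambda$; the Gaussian component is that of $\eps_i$ multiplied by $(1,W_{i1},\ldots,W_{iB})\otimes z_i$.

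The shift $\tilde\Delta$ need not lie in the range of the covariance. We therefore add independent $\cN(0,e^{-8L}I)$ vectors to the $\tilde\xi_i$. This preserves (A1) and (A2). By \eqref{jitter} and \eqref{sparse}, it changes the probability by at most $\Lambda/n$. The covariance becomes $H_1$, where now
\[
H_t=I\otimes\Sigma+e^{-8L}I+\frac tn\sum_{b\ge1}\sum_im_i^2\,(e_b\otimes z_i)(e_b\otimes z_i)^T .
\]
By Theorem \ref{th.edge} applied to $A-\tilde\Delta$, the non-coverage probability is
\begin{equation}\label{noncover}
f_{H_1}(\tilde\Delta)+n^{-1/2}R_1(\nabla)f_{H_1}(\tilde\Delta)+O(\Lambda/n).
\end{equation}

Apply Proposition \ref{prop.smooth} with reference covariance $H_0$ and $C_2$ large. By \eqref{sparse}, $|v|_s\le\Lambda\|v\|_\infty$, and the unrestricted norm of $v$ is at most $e^{5L}\|v\|_\infty$. Hence $\rho(\tilde\Delta)\le\Lambda\|h\|_1$ and $\rho(e_b\otimes z_i)\le\Lambda$. The function $f_{H_1}$ is even, so its derivatives of odd order vanish at zero. Thus \eqref{noncover} equals
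\[
f_{H_1}(0)+O\big(\Lambda\{\|h\|_1^2+n^{-1/2}\|h\|_1+n^{-1}\}\big).
\]
The heat equation gives $|f_{H_1}(0)-f_{H_0}(0)|\le\Lambda n^{-1}\sum_im_i^2\le\Lambda\|h\|_1^2$, and $f_{H_0}(0)=\alpha$ by $(*)$. Averaging over $h$ completes the proof. \hfill$\Box$

\subsection{Proofs of Theorems \ref{th.double} and \ref{th.any}}\label{app.tests}

Let $w_i\in\R^d$ be i.i.d.\ and independent of the data, with $\EE w_iw_i^T=I$ and coordinates whose $L^q$ norms are at most $K_1q^2$. By Minkowski's inequality, the vectors $w_i\otimes\xi_i$ satisfy (A1) with $KK_1\sqrt d$ and $\nu+2$. They also inherit (A2) when it is assumed, because $\EE\|\sum_bw_{ib}V_i^Tu_b\|^2=\sum_b\EE\|V_i^Tu_b\|^2$.

\paragraph{Proof of Theorem \ref{th.double}.}
Take $w_i=(W_{ib}W'_{ibc})_{b,c}$, so that $\EE w_iw_i^T=I$. Given the $\upsilon_b$, the rejection region lies in $\cP(L)$ with $L=(B+1)^2\log(4np)$. Apply Theorem \ref{th.edge} with $k=1$ and integrate over the $\upsilon_b$. Call the blocks $(b,0),\ldots,(b,B)$ group $b$. Under $Q_0$ the groups are i.i.d., so the leading term is $\alpha$. It remains to show that the contribution of $Q_1$ vanishes.

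Since $\EE W_{ib}^3=1$ for every $b\ge0$, the third moments of $w_i$ within a group are the same for all groups. The corresponding part of $Q_1$ has total mass zero and is invariant under permutations of the groups. As in $(*)$, it contributes zero.

The only other non-zero third moments involve the index $(0,0)$ once and an index $(b,c)$, $b\ge1$, twice. Their contribution is a combination of the operators $\partial_{e_{00}\otimes v}\sum_c\partial^2_{e_{bc}\otimes v}$, $v\in\cV$. By the heat equation, $\frac12\sum_c\partial^2_{e_{bc}\otimes v}$ is the derivative at $t=0$ of replacing $\Sigma$ by $\Sigma+tvv^T$ in all blocks of group $b$. For every $t\ge0$, and under any shift of group $0$, the variable $r_b$ is uniform on $[0,B+1]$ and independent of the other groups. So the rejection probability does not depend on $t$, and this contribution vanishes too. \hfill$\Box$

\paragraph{Proof of Theorem \ref{th.any}.}
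We first construct $\omega^0$. Let $J=\lfloor(k+1)/2\rfloor$ and $R\ge1$, and solve the Vandermonde system
\[
\sum_{l=1}^Jt_l(Rl)^{2j+1}=-1\qquad(j=1,\ldots,J).
\]
Its solution satisfies $|t_l|\le CR^{-3}$. Place unit mass at $1$ and mass $|t_l|$ at $\mathrm{sgn}(t_l)Rl$. This measure has vanishing moments of orders $3,5,\ldots,2J+1$. Its moments of orders $0$, $1$ and $2$ are $1+O(1/R)$. Normalize it, rescale it to have mean one, and take $R=C/\delta$. This gives \eqref{weights}.

Now let $\tilde\xi_i=(1,\zeta_{i1},\ldots,\zeta_{iB})\otimes\omega_i\xi_i$. These vectors satisfy (A1) by the remark above. Moreover $\tilde\xi_i=U_i+\delta U_ig_i$ with $U_i=(1,\zeta_{i1},\ldots,\zeta_{iB})\otimes\omega_i^0\xi_i$, and
\[
\EE(\delta u^TU_i)^2=\frac{\delta^2}{1+\delta^2}\Var(u^T\tilde\xi_i).
\]
So (A1) and (A2) both hold with $K$ replaced by $CK\sqrt{B+1}/\delta$, and Theorem \ref{th.edge} applies to the set $A$ of Section \ref{app.two}.

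All joint moments of $\tilde\xi_i$ of odd order at most $k+2$ vanish: those of order one because $\EE\xi_i=0$, and the others by \eqref{weights}. Hence, up to order $k+2$, $\tilde\xi_i$ has the same cumulants as $\zeta_{i0}\tilde\xi_i$, where $\zeta_{i0}$ is a further independent sign. The blocks of $\zeta_{i0}\tilde\xi_i$ are exchangeable. Therefore $\sum_{j\le k}n^{-j/2}Q_j$ is invariant under permutations of the blocks. It has total mass one, and it vanishes on ties because it has a density with respect to $Q_0$. By $(*)$ it gives $A$ the mass $\alpha$. \hfill$\Box$

\end{document}
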